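\documentclass{amsproc}
\usepackage{amssymb,amsmath}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\lin{{\rm lin}}
\def\Vol{{\rm Vol}}
\def\vol{{\rm vol}}
\def\conv{{\rm conv}}
\def\one{{\mathbf 1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{coro}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{The Volume of Lattice Polytopes of Degree $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Treutlein, the normalized volume of a lattice polytope of
degree $2$ is bounded linearly in the leading coefficient of its
$h^*$-polynomial, independently of the dimension. We prove such a linear
bound for every degree $d$. The constant is doubly exponential in $d$ and
optimal up to a factor $e^{O(d^2\log d)}$. The proof also gives the volume
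conjecture of Zaks, Perles and Wills in dimension $d$ up to a factor
$(2d^2)^d$. Moreover, we extend Treutlein's inequality to a complete
description of the triples $(h_1^*,h_2^*,h_3^*)$ of arbitrary lattice
polytopes.
\end{abstract}

\maketitle

\section{Introduction}

Let $P\subset\R^n$ be an $n$-dimensional polytope with vertices in $\Z^n$.
We write $P^\circ$ for its interior, $\vol(P)$ for its Euclidean volume and
$\Vol(P)=n!\,\vol(P)$ for its normalized volume. The $h^*$-polynomial
\[h^*_P(t)=(1-t)^{n+1}\sum_{k\geq0}|kP\cap\Z^n|\,t^k
=1+h_1^*t+\cdots+h_d^*t^d\]
has non-negative integer coefficients with sum $\Vol(P)$. Its degree $d$ is
called the degree of $P$, and its leading coefficient is
\[i:=h_d^*=\Big|\big((n+1-d)P\big)^\circ\cap\Z^n\Big|\geq1.\]
Affine unimodular equivalence is denoted by $\cong$. We define
\[\sigma_j:=1\ \ (j\leq1),\qquad
\sigma_{j+1}:=\sigma_j(\sigma_j+1)\ \ (j\geq1).\]
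Thus $\sigma_1,\sigma_2,\ldots$ is $1,2,6,42,1806,\ldots$, the numbers
$\sigma_j+1$ with $j\geq1$ form Sylvester's sequence, and
$\sigma_d\geq2^{2^{d-2}}$ for $d\geq2$.

\medskip

Our starting point is the following result. It is due to Scott \cite{Sc}
for polygons and to Treutlein \cite{Tr} in arbitrary dimension.

\begin{theorem}[Treutlein]
A lattice polytope $P$ of degree $2$ with $(h_1^*,h_2^*)\neq(7,1)$ satisfies
$\Vol(P)\leq4(i+1)$, or equivalently $h_1^*\leq3h_2^*+3$.
\label{Deg2}
\end{theorem}

Batyrev \cite{Ba} conjectured that in every degree the volume is bounded in
terms of $d$ and $i$. Haase, Nill and Payne \cite[Theorems 1.2 and 4.1]{HNP}
proved this by means of Cayley sums. The Cayley sum $P_0*\cdots*P_s$ of
lattice polytopes $P_0,\ldots,P_s\subset\R^q$, $s\geq0$, is the convex hull
of $P_0\times\{0\},P_1\times\{e_1\},\ldots,P_s\times\{e_s\}$ in $\R^{q+s}$.

\begin{theorem}[Haase, Nill, Payne]
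Let $P$ be an $n$-dimensional lattice polytope of degree $d\geq1$ and
$N:=(d^2+19d-4)/2$. Then $P\cong P_0*\cdots*P_s$ for lattice polytopes
$P_j\subset\R^q$ with $q\leq N$ and $q+s=n$. Furthermore
\[\Vol(P)\leq N^N(N!)^{N+1}(8N)^{N^2}15^{N^22^{2N+1}}\,i^N.\]
\label{Cayley}
\end{theorem}

The exponent of $i$ is quadratic in $d$ here, and so is the double logarithm
of the constant. Tsuchiya \cite{Ts} recently obtained bounds linear in $i$
when $h^*_P$ has only three terms. In the opposite direction, Zaks, Perles
and Wills \cite{ZPW} constructed the simplex
\[S_{d,i}:=\conv\big(0,(\sigma_1+1)e_1,\ldots,(\sigma_{d-1}+1)e_{d-1},
(i+1)\sigma_de_d\big)\subset\R^d.\]
It has $i$ interior lattice points, hence degree $d$, and
$\Vol(S_{d,i})=\sigma_d^2(i+1)$. For $d=2$ this is the bound of Theorem
\ref{Deg2}. We show that in every degree these simplices are close to
extremal among polytopes of all dimensions.

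\begin{theorem}
Let $P\subset\R^n$ be an $n$-dimensional lattice polytope of degree $d\geq1$,
let $i$ be the leading coefficient of $h_P^*$, and let $N:=(d^2+19d-4)/2$.
Then:
\begin{enumerate}
\item[$(1)$] $\Vol(P)\leq(2N^3)^N\,\sigma_d^2\;i$.
\item[$(2)$] $\Vol(P)\leq n!\,(2n)^n\,\sigma_d^2\;i$.
\item[$(3)$] A line contains at most $\sigma_d(i+1)+1$ lattice points of $P$.
\end{enumerate}
\label{Main}
\end{theorem}

Statement (3) is sharp, as the longest edge of $S_{d,i}$ shows. Comparing
(1) with $\Vol(S_{d,i})$, we get

\begin{coro}
There is a smallest constant $C_d$ such that $\Vol(P)\leq C_d(i+1)$ for all
lattice polytopes $P$ of degree $d$, and
\[\sigma_d^2\leq C_d\leq e^{O(d^2\log d)}\,\sigma_d^2.\]
In particular $C_d=\sigma_d^{2+o(1)}$ for $d\to\infty$.
\label{Const}
\end{coro}

Theorem \ref{Main} is also new in the classical case $n=d$ of polytopes with
interior lattice points. For these, the Zaks--Perles--Wills conjecture
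predicts $\Vol(P)\leq\sigma_d^2(i+1)$ if $d\geq3$. The case $d=3$ was
recently completed by Liu, Tang, Tao and Zhang \cite{LTTZ}. For general $d$,
volume bounds were given by Hensley \cite{He}, by Lagarias and Ziegler
\cite{LZ} and by Pikhurko \cite{Pi}. The best one known to us is
\[\vol(P)\leq\big(d(2d+1)\sigma_{2d+1}\big)^d\,i\]
by Averkov, Kr\"umpelmann and Nill \cite{AKN2}, who also proved
$\Vol(P)\leq(d+1)\sigma_d^2\,i$ for simplices. Note that
$\sigma_{2d+1}^d\geq\sigma_d^{d2^{d+1}}$. Statement (2) lowers this exponent
of $\sigma_d$ to the conjectured value $2$ for all polytopes.

\begin{coro}
A $d$-dimensional lattice polytope $P$ with exactly $i\geq1$ interior lattice
points satisfies $\Vol(P)\leq(2d^2)^d\,\sigma_d^2\;i$.
\label{ZPW}
\end{coro}

Theorem \ref{Main} does not give the exact value of $C_d$, and for $d=2$ its
constant is worse than that of Theorem \ref{Deg2}. Our second result extends
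Theorem \ref{Deg2} without any loss. Balletti and Higashitani \cite{BH}
proved that every lattice polytope with $h_3^*=0$ satisfies one of the
conditions (1)--(3) below. We remove the assumption on $h_3^*$.

\begin{theorem}
Non-negative integers $h_1^*,h_2^*,h_3^*$ are the coefficients of
$t,t^2,t^3$ in the $h^*$-polynomial of a lattice polytope (of any dimension
and degree) if and only if at least one of the following conditions holds:
\begin{enumerate}
\item[$(1)$] $h_2^*=0$,
\item[$(2)$] $h_1^*\leq3h_2^*+3$,
\item[$(3)$] $(h_1^*,h_2^*)=(7,1)$,
\item[$(4)$] $h_1^*<h_2^*+h_3^*$.
\end{enumerate}
\label{Triple}
\end{theorem}

So the hypothesis $h_3^*=0$ of \cite{BH} can be weakened to
$h_3^*\leq h_1^*-h_2^*$, and no further. The proof relies on Theorem
\ref{Deg2} and on the reduction to Lawrence prisms used in \cite{BH}.

\medskip

Section 2 contains the lemmas and indicates the origin of the methods.
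Theorems \ref{Main} and \ref{Triple} are proved in Section 3. The theorems of
Carath\'eodory, Minkowski and Brunn--Minkowski that we use can be found in
\cite{Gr}.

\section{Preparations}

Moving an interior lattice point away from the boundary by Diophantine
approximation is an idea from \cite{He}, \cite{LZ} and \cite{Pi}. Averkov
\cite{Av} turned it into product-sum inequalities for barycentric
coordinates, which were solved in \cite{AKN1} and generalized in \cite{AKN2}.
The first two lemmas adapt this method to multiples of a polytope. For $c=1$
the first one is known, and we follow Soundararajan's argument \cite{So} for
that case.

\begin{lemma}
Let $m\geq c\geq1$ be integers and $1\geq\beta_1\geq\cdots\geq\beta_m>0$.
Suppose
\[\beta_1\cdots\beta_k\leq c-(\beta_1+\cdots+\beta_k)\qquad(1\leq k\leq m).\]
Then $\beta_1+\cdots+\beta_m\leq c-1/\sigma_{m+2-c}$.
\label{ProdSum}
\end{lemma}

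\begin{proof}
Put $\gamma_j:=1$ for $1\leq j<c$ and $\gamma_{c-1+j}:=1/(\sigma_j+1)$ for
$j\geq1$. The recursion for $\sigma_j$ gives
\[\gamma_1\cdots\gamma_k=c-(\gamma_1+\cdots+\gamma_k)=1/\sigma_{k+2-c}
\qquad(k\geq c).\]
If the assertion fails, there is a smallest $k\leq m$ with
$\sum_{j\leq k}\beta_j>\sum_{j\leq k}\gamma_j$. As $\beta_j\leq1$, we have
$k\geq c$. So the hypothesis yields
$\beta_1\cdots\beta_k<\gamma_1\cdots\gamma_k$. By the minimality of $k$, the
sums $D_l:=\sum_{j=l}^k(\gamma_j-\beta_j)$ are negative for $1\leq l\leq k$.
Therefore
\[\sum_{j=1}^k\log\frac{\gamma_j}{\beta_j}
\leq\sum_{j=1}^k\frac{\gamma_j-\beta_j}{\beta_j}
=\frac{D_1}{\beta_1}+\sum_{l=2}^k\Big(\frac1{\beta_l}-\frac1{\beta_{l-1}}
\Big)D_l<0,\]
a contradiction.
\end{proof}

We write $\{x\}=x-\lfloor x\rfloor$. What matters in the next lemma is that
the bound depends only on the difference $m-c$.

\begin{lemma}
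Let $m\geq0$ and $c$ be integers, $\alpha>0$ and
$\beta_1,\ldots,\beta_m\geq0$. Suppose that $\alpha+\sum_j\beta_j$ is an
integer not exceeding $c$. Then there is an integer $M\geq1$ with
\[M\alpha\geq\frac1{\sigma_{m+2-c}}\qquad\text{and}\qquad
H(M):=M\alpha+\sum_{j=1}^m\{M\beta_j\}\leq c.\]
\label{Dioph}
\end{lemma}

\begin{proof}
We use induction on $m$. Every $H(M)$ is an integer, $H(1)\leq c$, and
$H(M)\geq M\alpha$. So there is a largest $M_0$ with $H(M_0)\leq c$.
Replacing $\alpha$ by $M_0\alpha$ and $\beta_j$ by $\{M_0\beta_j\}$ replaces
$H(M)$ by $H(MM_0)$. Hence we may assume
\begin{equation}
0\leq\beta_j<1,\qquad H(1)\leq c,\qquad H(M)>c\ \text{ for all }M\geq2,
\label{max}
\end{equation}
and we have to show $\alpha\geq1/\sigma_{m+2-c}$. This is clear if
$\alpha\geq1$, in particular if $m=0$. So let $\alpha<1$ and $m\geq1$. If
some $\beta_j$ is zero, we omit it and apply the induction hypothesis. By
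\eqref{max} the resulting $M$ is $1$, so
$\alpha\geq1/\sigma_{m+1-c}\geq1/\sigma_{m+2-c}$. Thus we may assume
$\beta_1\geq\cdots\geq\beta_m>0$.

\smallskip

\textbf{Case 1:} $H(1)\leq c-1$.

If $m=1$, then $H(1)=1$ and $H(2)\leq2\leq c$, contrary to \eqref{max}. So
$m\geq2$. We apply the induction hypothesis to $\alpha$, the $m-1$ numbers
$\beta_1+\beta_2,\beta_3,\ldots,\beta_m$ and the integer $c-1$. It gives an
$M$ with $M\alpha\geq1/\sigma_{m+2-c}$. Since
$\{M\beta_1\}+\{M\beta_2\}\leq\{M(\beta_1+\beta_2)\}+1$, this $M$ satisfies
$H(M)\leq c$. Hence $M=1$.

\smallskip

\textbf{Case 2:} $H(1)=c$.

Here $c=\alpha+\sum_j\beta_j<m+1$, so $m\geq c$. By Lemma \ref{ProdSum} it
suffices to prove
\[\beta_1\cdots\beta_k\leq\rho_k:=c-(\beta_1+\cdots+\beta_k)
\qquad(1\leq k\leq m).\]
Suppose that this fails for some $k$. On $\R^{k+1}$ consider the linear forms
\[L_0:=cy-(z_1+\cdots+z_k),\qquad L_j:=\beta_jy-z_j\quad(1\leq j\leq k).\]
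Because $L_0-L_1-\cdots-L_k=\rho_ky$, their determinant has absolute value
$\rho_k\geq\alpha>0$. The symmetric convex set given by $|L_0|<1$ and
$|L_j|<\beta_j$ therefore has volume
$2^{k+1}\beta_1\cdots\beta_k/\rho_k>2^{k+1}$. By Minkowski's first theorem it
contains an integer point $(y,z_1,\ldots,z_k)\neq0$. We have $y\neq0$ because
$\beta_j<1$, so we may assume $y>0$. The integer $L_0$ vanishes at this
point, i.e. $\sum_jz_j=cy$. For $M:=y+1\geq2$ and $j\leq k$ we get
$M\beta_j-z_j=\beta_j+L_j>0$, hence $\lfloor M\beta_j\rfloor\geq z_j$.
Consequently
\[H(M)=Mc-\sum_{j=1}^m\lfloor M\beta_j\rfloor\leq Mc-cy=c,\]
contrary to \eqref{max}.
\end{proof}

Now let $P_0,\ldots,P_s\subset\R^p$ be lattice polytopes whose Minkowski sum
$Q:=P_0+\cdots+P_s$ has dimension $p$. We allow $p=0$, in which case
$Q^\circ=Q$. For $\lambda\in\R_{\geq0}^{s+1}$ put
\[Q_\lambda:=\lambda_0P_0+\cdots+\lambda_sP_s,\qquad
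|\lambda|:=\lambda_0+\cdots+\lambda_s.\]
With $\one:=(1,\ldots,1)$ we have $Q=Q_\one$. Let
$K\subset\R^p\times\R^{s+1}$ be the cone generated by the vectors $(v,e_j)$,
where $0\leq j\leq s$ and $v$ is a vertex of $P_j$. This is the cone over
$P_0*\cdots*P_s$, graded by $|\lambda|$. It has dimension $p+s+1$, and its
fibre over $\lambda$ is $Q_\lambda$. Hence
\begin{equation}
(x,\lambda)\in K^\circ\iff
\lambda_0,\ldots,\lambda_s>0\ \text{ and }\ x\in Q_\lambda^\circ.
\label{int}
\end{equation}

The following lemma is the main tool. The point $g$ in it need not be a
lattice point, and the bound on $\alpha$ does not deteriorate as $s$ grows.

\begin{lemma}
Let $a\in\Z_{\geq1}^{s+1}$ with $Q_a^\circ\cap\Z^p\neq\emptyset$, and put
$w:=|a|-(s+1)$. Let $r$ be an integer such that $r=s+1$ or
$\max(p,w+1)\leq r\leq s$. Then for every $g\in Q$ there are
$b\in\Z_{\geq1}^{s+1}$ with $|b|=|a|$ and a real number $\alpha$ with
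\[\frac1{r\,\sigma_{p-w+1}}\leq\alpha\leq\min_jb_j,\]
such that $\alpha g+Q_{b-\alpha\one}$ contains a lattice point.
\label{Deep}
\end{lemma}

\begin{proof}
Choose $x\in Q_a^\circ\cap\Z^p$, and let $\alpha_0\in[0,1]$ be maximal with
$(x,a)-\alpha_0(g,\one)\in K$. By \eqref{int} we have $\alpha_0>0$. If
$\alpha_0=1$, we take $b=a$ and $\alpha=1$.

Otherwise $(x,a)-\alpha_0(g,\one)$ lies in a proper face of $K$. By
Carath\'eodory's theorem it is a positive combination of at most $p+s$
generators of $K$. So there are disjoint index sets $I_0,\ldots,I_s$ with
$\sum_j|I_j|\leq p+s$, and for $l\in I_j$ a vertex $v_l$ of $P_j$ and a
number $\beta_l>0$, such that
\[x=\alpha_0g+\sum_l\beta_lv_l,\qquad
a_j=\alpha_0+\sum_{l\in I_j}\beta_l\quad(0\leq j\leq s).\]
No $I_j$ is empty, since $\alpha_0<1\leq a_j$. Hence at most $p-1$ indices
$j$ have $|I_j|\geq2$. Choose a set $J\subseteq\{0,\ldots,s\}$ of cardinality
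$r$ containing all of them, and let $I:=\bigcup_{j\in J}I_j$. Then
\[|I|\leq p+s-(s+1-r)=p+r-1,\qquad
r\alpha_0+\sum_{l\in I}\beta_l=\sum_{j\in J}a_j\leq r+w.\]
We apply Lemma \ref{Dioph} to $r\alpha_0$, the numbers $\beta_l$ with
$l\in I$, and $c=r+w$. As $|I|+2-c\leq p-w+1$, we obtain an integer $M\geq1$
such that
\[\alpha:=M\alpha_0\qquad\text{and}\qquad
b_j:=\alpha+\sum_{l\in I_j}\{M\beta_l\}\quad(0\leq j\leq s)\]
satisfy $r\alpha\geq1/\sigma_{p-w+1}$ and $\sum_{j\in J}b_j\leq r+w$. Each
$b_j=Ma_j-\sum_{l\in I_j}\lfloor M\beta_l\rfloor$ is an integer, and
$b_j\geq\alpha>0$. Moreover
\[x':=Mx-\sum_l\lfloor M\beta_l\rfloor v_l=\alpha g+\sum_l\{M\beta_l\}v_l\]
is a lattice point of $\alpha g+Q_{b-\alpha\one}$.

We claim that $|b|\leq s+1+w=|a|$. This is clear if $r=s+1$. Otherwise $r>w$,
so $b_j=1$ for some $j\in J$, and therefore $\alpha\leq1$. For $j\notin J$ we
have $|I_j|=1$, hence $b_j<2$, i.e. $b_j=1$. This proves the claim. Finally
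we increase $b_0$ by $|a|-|b|$ and add $|a|-|b|$ times a vertex of $P_0$ to
$x'$.
\end{proof}

The next estimate comes from the integral used in \cite[Section 4]{HNP}. We
expand the integrand into mixed volumes instead of enclosing $Q$ in a cube.

\begin{lemma}
$\Vol(P_0*\cdots*P_s)\leq p!\,\vol(Q)$.
\label{Mixed}
\end{lemma}

\begin{proof}
By Minkowski's theorem on mixed volumes,
$\vol(Q_\lambda)=\sum_{|\mu|=p}c_\mu\lambda^\mu$ with $c_\mu\geq0$, where
$\mu\in\Z_{\geq0}^{s+1}$. The integral of $\lambda^\mu$ over the simplex
$\{\lambda\geq0,\ |\lambda|=1\}$ with respect to
$d\lambda_1\cdots d\lambda_s$ equals $\mu_0!\cdots\mu_s!/(p+s)!$. Thus
\[\Vol(P_0*\cdots*P_s)=\sum_\mu c_\mu\,\mu_0!\cdots\mu_s!
\leq p!\sum_\mu c_\mu=p!\,\vol(Q).\qedhere\]
\end{proof}

The last lemma is needed only for Theorem \ref{Triple}. For
$a\in\Z^n_{\geq0}$ with $V:=|a|\geq1$ let
\[K(a):=\big\{(x,y)\in\R^n_{\geq0}\times\R\ :\
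0\leq y\leq\langle a,x\rangle\big\}.\]
We call $x_1+\cdots+x_n$ the level of a point $(x,y)\in\R^n\times\R$. The
slice $L(a)$ of $K(a)$ at level $1$, taken with respect to $\Z^{n+1}$, is the
Lawrence prism with heights $a_1,\ldots,a_n$.

\begin{lemma}
Let $\Gamma\supseteq\Z^{n+1}$ be a lattice all of whose points have integer
level. The $h^*$-polynomial of $L(a)$ with respect to $\Gamma$ is the sum of
the polynomials
\[t^{|\tau|}\big(f+(V-f)t\big),\qquad
f:=\lfloor\langle a,\tau\rangle-\eta\rfloor+1\in\{0,\ldots,V\},\]
over all $(\tau,\eta)\in\Gamma\cap\big([0,1)^n\times[0,1)\big)$. The origin
contributes $1+(V-1)t$.
\label{Prism}
\end{lemma}

\begin{proof}
The points $(\tau,\eta)$ represent the cosets of $\Z^{n+1}$ in $\Gamma$. From
$-1<\langle a,\tau\rangle-\eta<V$ we get $0\leq f\leq V$. The points of
$K(a)$ in the coset of $(\tau,\eta)$ are the $(\tau+\mu,\eta+l)$ with
$\mu\in\Z_{\geq0}^n$, $l\in\Z$ and $0\leq l<\langle a,\mu\rangle+f$. Counting
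them by level gives
\[t^{|\tau|}\sum_{\mu}\big(\langle a,\mu\rangle+f\big)t^{|\mu|}
=t^{|\tau|}\Big(\frac{Vt}{(1-t)^{n+1}}+\frac{f}{(1-t)^n}\Big)
=\frac{t^{|\tau|}\big(f+(V-f)t\big)}{(1-t)^{n+1}}.\qedhere\]
\end{proof}

\section{The Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $P\cong P_0*\cdots*P_s$ be any Cayley decomposition with
$P_j\subset\R^q$ and $n=q+s$. Put $r:=\min(s+1,q)$. We will show
\begin{equation}
\Vol(P)\leq q!\,(2qr)^q\,\sigma_d^2\;i.
\label{general}
\end{equation}
For the decomposition of Theorem \ref{Cayley} we have $r\leq q\leq N$, which
gives (1). The trivial decomposition has $s=0$, $q=n$ and $r=1$, which gives
(2).

\smallskip

We use the notation $Q$, $Q_\lambda$ of Section 2. By \eqref{int},
\begin{equation}
i=\sum_b|Q_b^\circ\cap\Z^q|,
\label{count}
\end{equation}
where $b$ runs through the vectors in $\Z_{\geq1}^{s+1}$ with $|b|=n+1-d$.
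Since $i\geq1$, one of these vectors, say $a$, satisfies
$Q_a^\circ\cap\Z^q\neq\emptyset$. We have $w:=|a|-(s+1)=q-d$. In particular
$q\geq d$ and $q\geq w+1$.

Let $\ell_1\geq\cdots\geq\ell_q$ be the reciprocals of the successive minima
of $Q-Q$ with respect to $\Z^q$. Choose linearly independent
$u_1,\ldots,u_q\in\Z^q$ with $\ell_ju_j\in Q-Q$. The Brunn--Minkowski
inequality and Minkowski's second theorem give
\begin{equation}
\vol(Q)\leq2^{-q}\,\vol(Q-Q)\leq\ell_1\cdots\ell_q.
\label{minima}
\end{equation}
For $1\leq k\leq q$ define $T_k:=kr\,\sigma_{d+1-k}$.

\medskip

\textbf{Claim:} If $\ell_k>T_k$, then
$\displaystyle i\geq\prod_{j=1}^k\big(\lceil\ell_j/T_k\rceil-1\big)$.

\smallskip

We will project along $u_1,\ldots,u_k$. A projection along a single segment
is used in \cite{AKN1} to bound the lattice diameter; that result covers
statement (3) for $n=d$.

For each $j$ the polytope $Q$ contains a translate of $[0,\ell_j]u_j$.
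Averaging over $j\leq k$, we see that it contains a translate of
$\sum_{j\leq k}[0,\ell_j/k]u_j$. Choose $\theta\in(0,1)$ so close to $1$ that
$\lfloor\theta\ell_j/T_k\rfloor=\lceil\ell_j/T_k\rceil-1$ for all $j\leq k$.
Shrinking by the factor $\theta$ towards an interior point of $Q$, we obtain
a parallelepiped
\[Z=y+\sum_{j=1}^k[0,\theta\ell_j/k]\,u_j\subset Q^\circ.\]

Let $\pi:\R^q\to\R^{q-k}$ be a linear map with kernel
$\lin(u_1,\ldots,u_k)$ and $\pi(\Z^q)=\Z^{q-k}$. Then $\pi(Q_a)$ has an
interior lattice point. We apply Lemma \ref{Deep} to the lattice polytopes
$\pi(P_0),\ldots,\pi(P_s)$, with $p=q-k$ and $g=\pi(y)$. Our $r$ is
admissible because $q\geq\max(p,w+1)$, and we have $p-w+1=d+1-k$. So there
are a vector $b$ occurring in \eqref{count}, a number $\alpha$ with
$k/T_k\leq\alpha\leq\min_jb_j$, and a point $z\in Q_{b-\alpha\one}$ such that
$x:=\pi(z+\alpha y)$ is a lattice point.

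The set $z+\alpha Q^\circ$ is open and contained in $Q_b$. Hence
\[z+\alpha Z\subset Q_b^\circ\cap\pi^{-1}(x).\]
Choose $x_0\in\Z^q$ with $\pi(x_0)=x$. On $\pi^{-1}(x)$ we use the
coordinates with origin $x_0$ and basis $u_1,\ldots,u_k$. Points with integer
coordinates then belong to $\Z^q$, and $z+\alpha Z$ is a closed box with side
lengths $\alpha\theta\ell_j/k\geq\theta\ell_j/T_k$. It therefore contains at
least $\prod_{j\leq k}\lfloor\theta\ell_j/T_k\rfloor$ lattice points. By
\eqref{count}, the claim follows.

\medskip

Note that $T_j\leq qr\,\sigma_{d+1-j}$ and
\[\prod_{j=1}^q\sigma_{d+1-j}=\sigma_1\cdots\sigma_d\leq\sigma_d^2.\]
The last inequality follows by induction from $\sigma_{d-1}^2\leq\sigma_d$.
There are two cases.

\medskip

\textbf{Case 1:} $\ell_j\leq T_j$ for all $j$.

Then $\ell_1\cdots\ell_q\leq(qr)^q\sigma_d^2\leq(2qr)^q\sigma_d^2\,i$.

\medskip

\textbf{Case 2:} $\ell_k>T_k$ for some $k$.

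Take the largest such $k$. Every real $\xi>1$ satisfies
$\lceil\xi\rceil-1\geq\xi/2$, so the claim gives
$\ell_1\cdots\ell_k\leq(2T_k)^k\,i$. For $j\leq k$ we have
$T_k\leq qr\,\sigma_{d+1-j}$, and for $j>k$ we have $\ell_j\leq T_j$. Thus
\[\ell_1\cdots\ell_q\leq i\,(2T_k)^k\prod_{j>k}T_j
\leq i\,(2qr)^q\prod_{j=1}^q\sigma_{d+1-j}\leq(2qr)^q\sigma_d^2\;i.\]

\medskip

In both cases \eqref{general} follows from \eqref{minima} and Lemma
\ref{Mixed}.

For (3) we take the trivial decomposition, so that $Q=P$ and $T_1=\sigma_d$.
Either $\ell_1\leq\sigma_d$, or the claim gives $i\geq\ell_1/\sigma_d-1$.
Hence $\ell_1\leq\sigma_d(i+1)$. If a line contains $m+1\geq2$ lattice points
of $P$, then $mu\in P-P$ for a non-zero $u\in\Z^n$, and so $m\leq\ell_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Triple}]
Let $P$ be an $n$-dimensional lattice polytope with $h_2^*\geq1$. Denote by
$\tilde P$ the same polytope, taken with respect to the affine lattice
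generated by $P\cap\Z^n$, and by $\tilde h_j^*$ the coefficients of
$h^*_{\tilde P}$. By Hofscheier, Katth\"an and Nill
\cite[Corollary 1.6 and its proof]{HKN}, we have $\tilde h_1^*=h_1^*$ and
$\tilde h_j^*\leq h_j^*$ for all $j$, as well as $h_1^*\leq h_j^*$ for
$1\leq j<\deg\tilde P$.

\medskip

\textbf{Case 1:} $\deg\tilde P\geq3$.

Then $h_1^*\leq h_2^*$, so (2) holds.

\medskip

\textbf{Case 2:} $\deg\tilde P=2$.

By Theorem \ref{Deg2}, either $h_1^*\leq3\tilde h_2^*+3\leq3h_2^*+3$ or
$h_1^*=7$. If $h_1^*=7$, we get (3) for $h_2^*=1$ and (2) for $h_2^*\geq2$.

\medskip

\textbf{Case 3:} $\deg\tilde P\leq1$.

By the classification of Batyrev and Nill \cite[Theorem 2.5]{BN}, $\tilde P$
is an iterated lattice pyramid over $\conv(0,2e_1,2e_2)$ or a Lawrence prism.
In the first case $h_1^*=3$ and (2) holds. In the second case $P$ is a
polytope $L(a)$ with respect to a lattice $\Gamma$ as in Lemma \ref{Prism},
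and $V=\tilde h_1^*+1=h_1^*+1$. The origin already contributes $1+h_1^*t$ to
$h_P^*$. All summands in Lemma \ref{Prism} have non-negative coefficients, so
the other summands have no terms of degree less than $2$. Since $h_2^*\geq1$,
one of them has a term of degree $2$. This summand involves only $t^2$ and
$t^3$, and its coefficients add up to $V$. Therefore
$h_2^*+h_3^*\geq h_1^*+1$, which is (4).

\medskip

It remains to realize all these triples. The $h^*$-polynomial is
multiplicative under joins \cite[Lemma 1.3]{HT}, and for every $m\geq1$ there
is a lattice simplex with $h^*$-polynomial $1+mt^3$ (see
\cite[Section 2.2]{BH}). So $h_3^*$ can be increased arbitrarily without
changing $h_1^*$ and $h_2^*$. Under each of the conditions (1)--(3), the
polynomial $1+h_1^*t+h_2^*t^2$ is an $h^*$-polynomial by Henk and Tagami
\cite[Proposition 1.10]{HT}.

Thus we only have to treat $h_2^*\geq1$, $h_1^*>3h_2^*+3$ and
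$h_3^*=h_1^*+1-h_2^*$. We take $n=5$ and
\[a:=(2h_2^*-2,\,0,\,0,\,0,\,h_1^*-2h_2^*+3),\qquad
\Gamma:=\Z^6+\Z\big(\tfrac12,\tfrac12,\tfrac12,\tfrac12,0,0\big).\]
Then $V=h_1^*+1$, and the only non-trivial coset has $|\tau|=2$ and
$f=h_2^*$. By Lemma \ref{Prism}, the $h^*$-polynomial of $L(a)$ with respect
to $\Gamma$ is
\[1+h_1^*t+h_2^*t^2+(h_1^*+1-h_2^*)t^3.\qedhere\]
\end{proof}

\begin{rem}
Clearly $C_1=1$, and Theorem \ref{Deg2} gives $C_2=9/2$, attained by
$\conv(0,3e_1,3e_2)$. We do not know whether $C_d=\sigma_d^2$ for $d\geq3$.
This would imply the inequality conjectured by Zaks, Perles and Wills. By
\eqref{general}, a bound $q=O(d)$ in Theorem \ref{Cayley} would reduce the
factor in Corollary \ref{Const} to $e^{O(d\log d)}$.
\end{rem}

\end{document}
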